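\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathbb H}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{The full Lyapunov spectrum of a random product of surface homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Karlsson extended the leading exponent in Thurston's spectral theorem to ergodic products of homeomorphisms of a closed surface of genus $g$. Under the same hypothesis we show that there are $6g-6$ exponents, symmetric about zero, and that every nonzero signed geodesic current grows or decays at one of these rates. Karlsson's bounds for lengths of curves become an asymptotic formula with optimal error exponent.
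\end{abstract}

\section{Introduction}

Throughout, $M$ is a closed oriented surface of genus $g\geq2$ with a fixed hyperbolic metric, and $l(\gamma)$ is the geodesic length of an essential closed curve $\gamma$, simple or not. For $f$ in the mapping class group $MCG(M)$ put
\[
|f|=\sup_\gamma\left|\log\frac{l(f\gamma)}{l(\gamma)}\right|.
\]
This is the displacement of the base point of the Teichm\"uller space $\mathcal T$ in the symmetrized Thurston metric. An \emph{integrable ergodic cocycle} is a product $f_n=g_n\cdots g_1$, where $(g_n)$ is a stationary ergodic sequence in $MCG(M)$ and $\mathbb E|g_1|<\infty$.

Thurston's spectral theorem \cite{T88} says that under the powers of one mapping class the length of each simple closed curve has an exponential growth rate, and that only finitely many rates occur. Karlsson extended the leading rate to cocycles:

\begin{thm}[{\cite[Theorem 3]{K14}}]\label{thm:K}
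Let $f_n$ be an integrable ergodic cocycle and $\lambda=\lim e^{|f_n|/n}$. Almost surely there are a measured lamination $\mu\ne0$ and $c>0$ such that, given $0<\epsilon<1$,
\[
c\,i(\mu,\alpha)(\lambda-\epsilon)^n\leq l(f_n\alpha)\leq l(\alpha)(\lambda+\epsilon)^n
\]
for all large $n$ and all simple closed curves $\alpha$.
\end{thm}

For independent increments, Horbez \cite{H16} showed that every curve has a growth rate, with finitely many possible values. The extension to ergodic cocycles was announced by Horbez and Karlsson \cite{HK16}, see also \cite[\S8]{K19}.

These results follow one curve at a time, and curves behave like positive vectors under positive matrices. For a pseudo-Anosov map or a non-elementary random walk they detect a single exponent. Oseledets' theorem also gives the rates that appear after cancellation, including the negative ones. We prove the corresponding statement for surfaces.

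Geodesic currents \cite{B88} include closed curves, measured laminations, and the Liouville current $m_x$ of each $x\in\mathcal T$, which satisfies $i(m_x,\cdot)=l_x$. Let $V$ be the vector space of \emph{signed currents}, that is, of differences of two currents, and put
\[
N(v)=\sup_\gamma\frac{|i(v,\gamma)|}{l(\gamma)}.
\]
This is a norm on $V$ by Otal's theorem \cite{O90}. On positive currents it is comparable to length.

\begin{thm}\label{thm:main}
For any integrable ergodic cocycle there are constants
\[
\log\lambda=\theta_1\geq\theta_2\geq\dots\geq\theta_{6g-6},\qquad\theta_k=-\theta_{6g-5-k},
\]
such that almost surely the following hold.
\begin{enumerate}
\item[(a)] For every nonzero $v\in V$ the limit
\[
\theta(v)=\lim_{n\to\infty}\frac1n\log N(f_nv)
\]
exists and is one of the $\theta_k$.
\item[(b)] Every $\theta_k$ occurs. Every nonzero $\theta_k$ occurs for a difference of two measured laminations.
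\item[(c)] For $t\geq0$, the subspace $\{v:\theta(v)\leq t\}\cup\{0\}$ has codimension $\#\{k:\theta_k>t\}$ in $V$.
\end{enumerate}
\end{thm}

No independence or irreducibility is assumed, and one null set serves for the whole infinite-dimensional space $V$. The number $6g-6$ is optimal in every genus, as an example at the end of the paper shows. Theorem \ref{thm:K} takes the following sharp form.

\begin{thm}\label{thm:fine}
Suppose that $\theta_1=\dots=\theta_r>\theta_{r+1}$. Almost surely there are measured laminations $\mu_1^\pm,\dots,\mu_r^\pm$ with $l(f_n\mu_j^\pm)^{1/n}\to\lambda^{\pm1}$ such that, given $\epsilon>0$,
\[
\Big|\,i(f_n\alpha,\beta)-\sum_{j=1}^r i(\alpha,\mu_j^-)\,i(f_n\mu_j^+,\beta)\Big|\leq e^{(\theta_{r+1}+\epsilon)n}\,l(\alpha)\,l(\beta)
\]
for all large $n$ and all currents $\alpha,\beta$. The number $\theta_{r+1}$ cannot be replaced by a smaller one.
\end{thm}

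Taking $\beta=m_x$ gives an asymptotic formula for $l_x(f_n\alpha)$, uniform in $\alpha$. Taking $v=\alpha$ in Theorem \ref{thm:main} recovers the existence of growth rates for all curves. Taking differences gives the rate at which two orbits separate or approach each other:

\begin{cor}
Almost surely, for all distinct measured laminations $\alpha,\beta$ and all distinct $x,y\in\mathcal T$, each of the sequences
\[
\Big(\sup_\gamma\frac{|i(f_n\alpha,\gamma)-i(f_n\beta,\gamma)|}{l(\gamma)}\Big)^{1/n},\qquad
\Big(\sup_\gamma\frac{|l_{f_nx}(\gamma)-l_{f_ny}(\gamma)|}{l(\gamma)}\Big)^{1/n}
\]
converges to one of the numbers $e^{\theta_k}$.
\end{cor}

\textbf{Method of proof:}

We give $V$ a second norm, modelled on Thurston's norm for bounded measured laminations (cf.\ \cite{S05}). In this norm all mapping classes have essential norm bounded by one constant. Thieullen's multiplicative ergodic theorem \cite{Th87} then gives the positive exponents (Section 2). Its Oseledets spaces consist of transverse cocycles in the sense of Bonahon \cite{B96}, and their supports give invariant flat structures on subsurfaces (Section 3).

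The negative exponents are out of reach of this argument. For them we encode a signed current by regularized lengths of arcs, in the spirit of Penner's lambda lengths and Thurston's shears. We follow these lengths along the veering triangulations of Agol and Gu\'eritaud \cite{G16} (Section 4).

\textbf{Further comments:}

- The nonzero $\theta_k$ turn out to be exponents of Kontsevich--Zorich type. Their role here is like their role in the deviation of ergodic averages, found by Zorich \cite{Z97} and Forni \cite{F02}, and our Oseledets vectors resemble Bufetov's finitely additive measures \cite{Bu14}.

- For one pseudo-Anosov map, Bell and Schleimer \cite{BS15} studied the rate of convergence of projective laminations, and Faure, Gou\"ezel and Lanneau \cite{FGL19} computed the Ruelle spectrum from cohomology. Arana-Herrera \cite{A21} has effective estimates for intersection numbers along mapping class group orbits. Periodic approximation of $\theta_1$ is studied in \cite{KM25}.

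- We do not determine when a random walk has $6g-6$ distinct exponents, and we do not treat the holomorphic self-maps considered in \cite{K14}.

\section{Proof of Theorem \ref{thm:main}: the positive exponents}

By passing to the natural extension we may take $\Omega=MCG(M)^{\mathbb Z}$ with the shift $T$. Then $f_n(\omega)$ is defined for $n\in\mathbb Z$, and $f_{n+k}(\omega)=f_k(T^n\omega)f_n(\omega)$. Put $\chi=\log\lambda$. Since
\begin{equation}\label{eq:step}
|\log N(fv)-\log N(v)|\leq|f|,
\end{equation}
all upper and lower growth rates lie in $[-\chi,\chi]$. If $\chi=0$, the theorem holds with all $\theta_k=0$. We assume $\chi>0$.

We shall attach to $\omega$ finitely many measurable constants and finitely many almost sure asymptotic estimates. None of them involves the signed current $v$ of the theorem. By Egorov's theorem there is a set $\Omega_0$ of positive measure on which these constants are bounded and these estimates are uniform. Call $n$ \emph{good} if $T^n\omega\in\Omega_0$. By Birkhoff's theorem, consecutive good times $n<n'$ satisfy $n'-n=o(n)$ and $\sum_{n<k\leq n'}|g_k|=o(n)$. So by (\ref{eq:step}), upper and lower growth rates can be computed along good times. We fix a typical $\omega$. Constants $C$ and terms $o(n)$ may depend on $\omega$ and $v$.

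\subsection*{A Banach space of signed currents}

Write $M=\Gamma\backslash\HH$. A current is a $\Gamma$-invariant Radon measure on the unoriented geodesics of $\HH$. Mapping classes act on $\partial\HH$ through lifts. Let $m$ be the Liouville current of the fixed metric.

A \emph{box} $Q=I\times I'$ is the set of geodesics joining two intervals of $\partial\HH$ with disjoint closures. The intervals may be of any type. The box formed by the two complementary intervals is $Q^\perp$, and the two geodesics spanning these intervals are the \emph{sides} of $Q$. If the sides are at distance $d$, then \cite{B88}
\begin{equation}\label{eq:box}
m(Q)=2\log\cosh(d/2),\qquad e^{-m(Q)}+e^{-m(Q^\perp)}=1.
\end{equation}
Put
\[
\|v\|=\sup\{|v(Q)|:m(Q)\leq1\}.
\]
By cocompactness, $\|c\|\asymp l(c)$ for positive currents $c$. Let $\B$ be the completion of $V$. Its elements are invariant finitely additive functions on boxes. Subdividing a box gives
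\begin{equation}\label{eq:sub}
|v(Q)|\leq(1+m(Q))\|v\|.
\end{equation}
For $1\ne\gamma\in\Gamma$, a fundamental domain for $\gamma$ on the geodesics crossing its axis is a box $Q_\gamma=(\gamma^-,\gamma^+)\times[\zeta,\gamma\zeta)$. Thus $i(v,\gamma)=v(Q_\gamma)$ and $l(\gamma)=m(Q_\gamma)$. As weighted closed curves are dense among currents, we get $|i(v,c)|\leq N(v)l(c)\leq C\|v\|l(c)$ for every current $c$. So $N$ and $i(\cdot,c)$ extend continuously to $\B$.

\begin{lem}\label{lem:qc}
Each mapping class $f$ acts on $\B$ with $1+\|f\|\asymp e^{|f|}$. The image of the unit ball is covered by finitely many sets of diameter at most $9$.
\end{lem}

\begin{proof}
Let $K=\|fm\|\leq\|f\|$. If $m(fQ)\leq1$, then $m(Q)=(fm)(fQ)\leq K$. Hence
\[
\|fv\|\leq\sup\{|v(Q)|:m(Q)\leq K\}\leq(1+K)\|v\|.
\]
Now $K\asymp l(fm)=i(fm,m)=l(f^{-1}m)\leq Ce^{|f|}$. Testing on closed curves gives $e^{|f|}\leq C\max(\|f\|,\|f^{-1}\|)$. This proves the first claim.

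The corners of the boxes with $1\leq m(Q)\leq K$ range over a compact set modulo $\Gamma$. So there are finitely many boxes $Q_k$ such that each such $Q$, after a translation, lies in some $Q_k$ with $m(Q_k\setminus Q)\leq1$. The difference is a union of at most four disjoint boxes. Therefore
\[
\|fv\|\leq4\|v\|+\max_k|v(Q_k)|.
\]
Partition the unit ball into finitely many sets on which each $v(Q_k)$ varies by at most $1$.
\end{proof}

We use Thieullen's theorem \cite{Th87}, as stated in \cite[\S3]{FLQ13}. It concerns a norm-continuous cocycle of injective operators on a Banach space, over an ergodic homeomorphism of a Polish probability space, with log-integrable norm. Suppose that the covering radius of the image of the unit ball, by finitely many balls, grows at a rate below the top exponent. Then the exponents above that rate are isolated, and they have finite-dimensional measurable equivariant Oseledets spaces with closed equivariant complements.

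By Lemma \ref{lem:qc} this applies to both $(f_n)$ and $(f_{-n})$. For each sign we get a discrete set of exponents $\theta>0$, the largest being $\chi$, and for $t>0$ splittings
\begin{equation}\label{eq:split}
\B=\bigoplus_{\theta>t}E_\theta^\pm\oplus F_t^\pm .
\end{equation}
Vectors of $F_t^\pm$ grow at rate at most $t$ under $f_{\pm n}$, uniformly by the Banach--Steinhaus theorem. By the two-sided Oseledets theorem in finite dimensions, nonzero vectors of $E_\theta^\pm$ grow at rate $\theta$ under $f_{\pm n}$ and decay at rate $\theta$ under $f_{\mp n}$. Let $E^\pm$ be the algebraic sum of the $E_\theta^\pm$.

\subsection*{The Oseledets spaces live on laminations}

The \emph{support} of a subspace $E\subset\B$ is the set of geodesics of which every neighbourhood contains a box $Q$ with $w(Q)\neq0$ for some $w\in E$. Put $L^\pm=\supp E^\pm$. A \emph{plaque} of a lamination is the closure of a component of its complement in $\HH$.

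\begin{lem}\label{lem:supp}
Each of $L^\pm$ is a finite disjoint union of minimal geodesic laminations, none of them a closed curve. The spaces $E^\pm$ have finite dimension, and $N$ is a norm on them.
\end{lem}

\begin{proof}
For $w\in E^\pm$, (\ref{eq:sub}) gives
\begin{equation}\label{eq:wide}
|w(Q)|\leq\|f_{\mp n}w\|\,(1+m(f_{\mp n}Q)),\qquad\|f_{\mp n}w\|\to0 .
\end{equation}
For fixed $f$, (\ref{eq:box}) and (\ref{eq:sub}) show that $m(fQ)\to0$ as $m(Q)\to0$. Hence $w(Q)\to0$ as $m(Q)\to0$, so $w(Q)$ is a continuous function of the corners of $Q$. By finite additivity, $w(Q)=0$ whenever the interior of $Q$ misses the support of $w$.

If $w(Q)\neq0$, then $m(f_{\mp n}Q)\to\infty$ by (\ref{eq:wide}). By (\ref{eq:box}) this cannot hold both for $Q$ and for a box contained in $Q^\perp$. So no two geodesics of $L^\pm$ cross, and $L^\pm$ is a lamination. It has no isolated leaf, since a box near such a leaf splits into an arbitrarily small box and boxes missing $L^\pm$. The first claim now follows from the structure theory of laminations \cite{CB88}.

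For plaques $P,P'$ of $L^\pm$, the leaves separating them form a compact open subset of $L^\pm$, which has a well-defined mass $w(P,P')$. These masses form a transverse cocycle. They determine $w(Q)$ when no corner of $Q$ is the endpoint of a leaf, and hence for all $Q$ by continuity. Transverse cocycles form a finite-dimensional space \cite{B96}, so $\dim E^\pm<\infty$.

Finally, choose $\gamma\in\Gamma$ whose axis crosses two sides of $P$ other than the side facing $P'$. Choose $\gamma'$ likewise for $P'$. In the tree dual to a measure of full support on $L^\pm$, the two axes are disjoint and joined by the bridge $[P,P']$. A fundamental segment for $\gamma\gamma'$ therefore consists of translates of one for $\gamma$, one for $\gamma'$, and two copies of the bridge. So
\[
i(w,\gamma\gamma')=i(w,\gamma)+i(w,\gamma')+2w(P,P'),
\]
and $N(w)=0$ forces $w=0$.
\end{proof}

There are thus finitely many positive exponents, and (\ref{eq:split}) also holds for $t=0$. At good times $N\asymp\|\cdot\|$ on $E^+(T^n\omega)$. Consequently, \emph{if $v\notin F_0^+$, then $\theta(v)$ exists and is the largest $\theta$ for which $v$ has a nonzero component in $E_\theta^+$. If $v\in F_0^+$, the upper growth rate of $N(f_nv)$ is at most $0$.}

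\section{Proof of Theorem \ref{thm:main}: the invariant flat surfaces}

Replace $\Omega$ by an ergodic finite extension on which we can number, measurably and equivariantly, the minimal components $L_j^\pm$ of $L^\pm$ and the finitely many projective classes of ergodic transverse measures on each. Let $Y_j$ be the subsurface with geodesic boundary filled by $L_j^-$. These subsurfaces have disjoint interiors. Let $\chi_j>0$ be the largest $\theta$ with $L_j^-\subset\supp E_\theta^-$. Then $\max_j\chi_j=\chi$.

\begin{lem}\label{lem:pieces}
The lamination $L_j^-$ carries a nonzero transverse measure $\mu\in E^-_{\chi_j}$. The components of $L^+$ can be indexed by the same $j$ so that $L_j^+$ fills $Y_j$ and crosses $L_j^-$.
\end{lem}

\begin{proof}
Suppose a closed curve $\alpha$ crosses $\supp E_\theta^-$. Then a suitable $Q_\alpha$ contains a box $Q$ with $w(Q)\neq0$ for some $w\in E_\theta^-$. By (\ref{eq:wide}),
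\begin{equation}\label{eq:cross}
l(f_n\alpha)\geq m(f_nQ)\geq e^{\theta n-o(n)}.
\end{equation}
The same holds for $E^+_\theta$ in negative time.

Let $\chi'$ be the largest $\theta$ such that some closed curve $\gamma(\omega)$ in $Y_j$ has a nonzero component in $E_\theta^-$, or $0$ if there is none. It is constant by ergodicity. Choose a finite system of curves $G(\omega)$ filling $Y_j$. For a non-peripheral simple curve $\alpha$ in $Y_j$ and good $n$,
\[
l(f_n\alpha)\leq C\,i(f_n\alpha,G(T^n\omega))\leq C\|f_n^{-1}G(T^n\omega)\|\leq e^{\chi'n+o(n)}.
\]
So $\chi'\geq\chi_j$ by (\ref{eq:cross}). Along good times, the curves $f_n^{-1}\gamma(T^n\omega)$, scaled to norm one, approach the finite-dimensional space $E^-_{\chi'}$. A subsequence converges in $\B$, and weakly as measures, to a current $\mu\in E^-_{\chi'}$. It is supported in $L^-\cap Y_j=L_j^-$. Hence $\chi'=\chi_j$.

Next we show that $L^+$ crosses $L_j^-$. For $z\in T^1\HH$ use half-plane coordinates in which $z$ points upwards at $\sqrt{-1}$. Let $R_z$ be the set of geodesics with endpoints $-a<0<b$ and $1\leq\max(a,b)<e$. It is a union of two boxes, of total $m$-mass $1$. As $z$ flows along its geodesic, each crossing geodesic stays in $R_z$ for unit time. Therefore
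\[
i(v,\mu)=\int_{T^1M}v(R_z)\,d\hat\mu(z),
\]
where $\hat\mu$ is the flow-invariant measure of mass $l(\mu)$ defined by $\mu$. The formula extends from $V$ to $\B$ by continuity. If $L^+$ did not cross $L_j^-$, then $i(\cdot,\mu)$ would vanish on $E^+$. It also vanishes on $F_0^+$, where $|i(v,\mu)|\leq C\|f_nv\|\,l(f_n\mu)\to0$. This contradicts $i(m,\mu)>0$.

By recurrence, equivariant curves do not grow in either time direction. By (\ref{eq:cross}) they cross neither $L^-$ nor $L^+$. This applies to the boundaries of the subsurfaces filled by all the components. So a component of $L^+$ that crosses $L_j^-$ fills exactly $Y_j$. Reversing time shows that every component of $L^+$ arises in this way.
\end{proof}

Some ergodic component of $\mu$ decays at rate $\chi_j$. The rate of each numbered ergodic measure is a Birkhoff average, hence constant. So we can choose numbered ergodic measures $\mu_j^\pm$ on $L_j^\pm$, with $l(\mu_j^-)=1=i(\mu_j^-,\mu_j^+)$, such that
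\[
f_n\mu_j^\pm(\omega)=e^{\pm\tau_n}\mu_j^\pm(T^n\omega),\qquad\tau_n/n\to\chi_j\quad(n\to\pm\infty).
\]
We suppress the dependence of $\tau_n$ on $j$.

Collapse the boundary curves of $Y_j$ to marked points. By \cite{GM91} there is a unique quadratic differential $q_j(\omega)$ on this surface with vertical foliation $|dx|=\mu_j^-$ and horizontal foliation $|dy|=\mu_j^+$. Its \emph{singular points} are the zeros and the marked points. The class $f_n$ is represented by an affine map $q_j(\omega)\to q_j(T^n\omega)$ with derivative $\operatorname{diag}(e^{\tau_n},e^{-\tau_n})$. For a saddle connection $s$ of width $x(s)$ and height $y(s)$, put
\[
|s|_n=e^{\tau_n}x(s)+e^{-\tau_n}y(s).
\]
At good times, positive or negative, $|s|_n\geq1/C$ for all $s$, and the flat diameter is at most $C$. In particular no saddle connection is vertical or horizontal.

Let $\hat Y_j$ be the orientation double cover. Let $H_j$ be the anti-invariant part of its first real cohomology relative to the lifted singular points. For $u\in H_j$ write $u(s)$ for the value on either lift of $s$, oriented upwards. Given a triangulation by saddle connections, $H_j$ is the space of functions on its sides that satisfy the \emph{triangle relations}: in each triangle, the value on the tallest side is the sum of the other two. Put
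\[
\|u\|_n=\sup_s|u(s)|/|s|_n .
\]
In one step these norms change by a factor of at most $e^{|\tau_{n+1}-\tau_n|}\le e^{|g_{n+1}|}$. So Oseledets' theorem gives decompositions $u=\sum u_\theta$, with $|\theta|\leq\chi_j$, such that
\begin{equation}\label{eq:osel}
\|u\|_n=e^{o(n)}\max_\theta e^{\theta n}\|u_\theta\|_0
\end{equation}
uniformly in $u$. The classes $dy$ and $dx$ have exponents $\chi_j$ and $-\chi_j$.

The kernel of the map from $H_j$ onto the absolute cohomology $H^1(\hat Y_j)^-$ is spanned by finitely many classes that are permuted up to sign. So it has exponent $0$. The absolute cohomology is symplectic. Hence the nonzero exponents of $H_j$ are symmetric about $0$, with multiplicities.

Let $Y_j$ have genus $h_j$ and $b_j$ boundary curves. Then $\dim H^1(\hat Y_j)^-$ is $2h_j$ if $q_j$ is a square. Otherwise it is $2h_j-2$ plus the number of singular points of odd order. In both cases it is at most $6h_j-6+2b_j$. Thus
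\begin{equation}\label{eq:dim}
\sum_j\dim H^1(\hat Y_j)^-\leq6g-6,
\end{equation}
with equality exactly when $Y_1=M$ and $q_1$ has simple zeros. \emph{We define $\theta_1\geq\dots\geq\theta_{6g-6}$ to be the nonzero exponents of $\bigoplus_jH_j$, with multiplicities, completed by zeros.}

\section{Proof of Theorem \ref{thm:main}: the whole spectrum}

Fix a nonempty set $J$ of indices. Put
\[
L_J^\pm=\bigcup_{j\in J}L_j^\pm,\qquad H_J=\bigoplus_{j\in J}H_j,\qquad\kappa=\min_{j\in J}\chi_j,\qquad\sigma=\max_{j\notin J}\chi_j,
\]
with $\sigma=0$ if $J$ contains all indices. We write $\varepsilon_n$ for any quantity of the form $e^{-\kappa n+o(n)}$. Fix $v\in V$, and let $\bar v$ be its total variation, which is a current.

\subsection*{Prongs, edges and chains}

In $\HH$, collapse to a point each component of the preimage of $M\setminus\bigcup_{J}\operatorname{int}Y_j$. Give the lifts of the $Y_j$, $j\in J$, their flat metrics. We obtain a CAT(0) space made of completed universal covers glued in a tree-like pattern. Its singular points are called \emph{vertices}, and the vertical rays issuing from them are called \emph{prongs}. A \emph{junction} is a pair of distinct prongs at one vertex. As no saddle connection is vertical or horizontal, the dictionary between foliations and laminations \cite{L83} reads as follows.

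\begin{itemize}
\item Vertices correspond bijectively to plaques of $L_J^-$, and also to plaques of $L_J^+$.
\item A prong $\xi$ at $P$ ends at a point of $\partial\HH$, also denoted by $\xi$, where two sides of the $L_J^-$-plaque of $P$ meet. The other endpoints of these sides are distinct prongs $\xi_-,\xi_+$ at $P$, the \emph{neighbours} of $\xi$. The group $\Gamma$ acts freely on the prongs, with finitely many orbits.
\item The two horizontal rays adjacent to $\xi$ straighten to a side of the $L_J^+$-plaque of $P$. It cuts the circle into an open interval $I(\xi)\ni\xi$ and a closed interval $A(\xi)$. For a junction $(\xi,\eta)$ we have $I(\eta)\subset A(\xi)$.
\end{itemize}

Let $p_\xi$ be the centre of the ideal triangle $(\xi_-,\xi,\xi_+)$. Since there are finitely many orbits, every geodesic from $\xi$ to $A(\xi)$ passes within distance $C$ of $p_\xi$.

An \emph{edge} is a saddle connection $s$ that is the diagonal of an axis-parallel rectangle containing no other vertex. The vertical sides of the rectangle lie on prongs $\xi,\xi'$, the \emph{ends} of $s$. The horizontal leaves crossing $s$ separate $A(\xi)$ from $A(\xi')$. Also $\xi'\in A(\xi)$ and $\xi\in A(\xi')$. The box $B(s)=A(\xi)\times A(\xi')$ contains the vertical leaves crossing $s$. Put
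\[
\delta(s)=\bar v(B(s)).
\]
The segment $s$ crosses at most $C|s|_0$ triangles of a fixed triangulation by saddle connections. Assigning points of $\HH$ to these triangles equivariantly, we see that
\begin{equation}\label{eq:dist}
d(p_\xi,p_{\xi'})\leq C|s|_0 .
\end{equation}
A lift of $f_n$ takes vertices, prongs, neighbours and edges at $\omega$ to those at $T^n\omega$.

\begin{lem}\label{lem:thin}
For edges, $x(s)\to0$ if and only if $y(s)\to\infty$. In that case $x(s)=y(s)^{-1+o(1)}$ and $\delta(s)\leq x(s)^{1-o(1)}$.
\end{lem}

\begin{proof}
Let $s$ lie over $Y_j$. At time $0$ and at good times, the shorter side of its rectangle is at most $C$ and the longer side is at least $1/C$. So either hypothesis gives $y/x\to\infty$. Choose a good $n$ with $\frac12\log(y/x)=\chi_jn+o(n)$. At time $n$ the ratio of the sides is $e^{o(n)}$, so both sides are $e^{o(n)}$. This proves the claims about $x$ and $y$.

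Every leaf of $L_j^-$ crosses $L_j^+$, by minimality. By compactness there are $R,\epsilon>0$ with the following property: a geodesic passing $\epsilon$-close to a unit tangent vector of $L_j^-$ crosses $\mu_j^+$-mass at least $\epsilon$ within distance $R$ of that vector. Let $Q$ be a box that contains a leaf of $L_j^-$ and has $m(Q)$ small enough. By (\ref{eq:box}), all its geodesics pass $\epsilon$-close to one such vector. Hence $c(Q)\leq C\,i(c,\mu_j^+)$ for all currents $c$. The constants are uniform at good times.

The box $f_nB(s)^\perp$ has $\mu_j^+(T^n\omega)$-mass at least $e^{-\tau_n}y(s)$. If $n$ is good and this number exceeds a certain constant, then $m(f_nB(s))$ is small enough, by (\ref{eq:box}) and (\ref{eq:sub}). Therefore
\[
\delta(s)=(f_n\bar v)(f_nB(s))\leq C\,i(f_n\bar v,\mu_j^+(T^n\omega))=Ce^{-\tau_n}i(\bar v,\mu_j^+).
\]
Such an $n$ can be chosen with $\tau_n=(1-o(1))\log y(s)$.
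\end{proof}

A \emph{chain} is a path of edges $s_1,\dots,s_k$ through vertices $P_0,\dots,P_k$. Let $s_i$ have ends $\xi_i$ at $P_{i-1}$ and $\xi_i'$ at $P_i$. The chain is \emph{legal} if $\xi_i'\neq\xi_{i+1}$ for all $i$. In that case
\begin{equation}\label{eq:nest}
A(\xi_{i+1}')\subset I(\xi_{i+1})\subsetneq A(\xi_i').
\end{equation}
The chain is \emph{taut} if it crosses no nonsingular vertical or horizontal leaf twice. Taut chains are legal, because two edges with a common end cross common horizontal leaves.

Any two vertices are joined by a taut chain; compare the hulls of Minsky and Taylor \cite{MT17}. Indeed, the flat geodesic between them crosses no leaf twice. If one of its saddle connections is not an edge, then one of the two axis-parallel right triangles on it is obstructed by a vertex. Grow a triangle on the saddle connection, inside that right triangle, until it meets a vertex. Replace the saddle connection by the two segments through this vertex. The new path crosses the same leaves and has the same total width and height. It has more saddle connections, so the process stops.

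A \emph{loop} at a prong $\xi$ is a legal chain with $\xi_1=\xi$ and $\xi_k'=\gamma\xi$ for some $\gamma\in\Gamma$. Loops exist. To see this, let $\xi$ be at $P$. Take $\gamma$ with $\gamma A(\xi)\subset I(\xi)$, for instance a high power of an element with both fixed points in $I(\xi)$. Take a taut chain from $P$ to $\gamma P$. By (\ref{eq:nest}), a prong at $\gamma P$ other than $\gamma\xi$ and $\xi_k'$ lies in $I(\xi)\cap I(\xi_1)$. So $\xi_1=\xi$, and likewise $\xi_k'=\gamma\xi$.

\subsection*{Regularized lengths}

For $\bar v$-almost every geodesic, neither endpoint is a prong. Indeed, a recurrent geodesic asymptotic to $L^-$ is a leaf of $L^-$. Only countably many leaves end at prongs, and non-closed geodesics are not atoms.

Write $1_\ell(a,b)=1$ if the geodesic $\ell$ separates $a$ from $b$, and $1_\ell(a,b)=0$ otherwise. Let
\[
c_\ell(\xi)=\tfrac12\big(1_\ell(\xi,\xi_-)+1_\ell(\xi,\xi_+)-1_\ell(\xi_-,\xi_+)\big).
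\]
This is the indicator that $\ell$ separates $\xi$ from both neighbours. It equals $1_\ell(\xi,p_\xi)$ when $d(\ell,p_\xi)\geq1$. For distinct prongs put
\[
\Psi(\xi,\eta)=\int\big(1_\ell(\xi,\eta)-c_\ell(\xi)-c_\ell(\eta)\big)\,dv(\ell).
\]
If $z$ is any point of the geodesic $(\xi,\eta)$, the integrand vanishes unless $\ell$ passes within distance $1$ of $[p_\xi,z]\cup[z,p_\eta]$. So the integral converges. For an edge $s$ with ends $\xi,\xi'$, put $a(s)=-\Psi(\xi,\xi')$. By (\ref{eq:dist}),
\begin{equation}\label{eq:acrude}
|a(s)|\leq C|s|_0 .
\end{equation}
We call $v$ \emph{flat} if $\Psi$ vanishes on all junctions. This notion depends on $J$.

We need three properties of $\Psi$. First, by the definition of $c_\ell$,
\begin{equation}\label{eq:gauge}
\Psi(\xi,\xi_-)+\Psi(\xi,\xi_+)=\Psi(\xi_-,\xi_+).
\end{equation}
Second, for $1\neq\gamma\in\Gamma$ and any prongs $\xi,\eta$,
\begin{equation}\label{eq:period}
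\lim_{k\to\infty}\tfrac1k\Psi(\xi,\gamma^k\eta)=i(v,\gamma).
\end{equation}
Indeed, $(\xi,\gamma^k\eta)$ passes within bounded distance of $p_\xi$ and of $\gamma^kp_\eta$. So, up to a bounded error, $\Psi(\xi,\gamma^k\eta)$ is the $v$-mass of the geodesics separating these two points. Third, suppose that $\zeta,\xi'$ lie in one interval and $\xi,\zeta'$ in a disjoint one. The terms $c_\ell$ cancel in the following combination, and we get
\begin{equation}\label{eq:four}
\Psi(\zeta,\zeta')+\Psi(\xi',\xi)-\Psi(\zeta,\xi)-\Psi(\xi',\zeta')=\pm2v\big([\zeta,\xi']\times[\xi,\zeta']\big).
\end{equation}

Take a legal chain, with extra prongs $\xi_0'\neq\xi_1$ at $P_0$ and $\xi_{k+1}\neq\xi_k'$ at $P_k$. By (\ref{eq:nest}), the box $Q_i=[\xi_{i-1}',\xi_i']\times[\xi_i,\xi_{k+1}]$ lies in $B(s_i)$. Applying (\ref{eq:four}) to $Q_1,\dots,Q_k$ and adding gives
\begin{equation}\label{eq:chain}
\Psi(\xi_0',\xi_{k+1})=\sum_{i=0}^k\Psi(\xi_i',\xi_{i+1})+\sum_{i=1}^k\big(a(s_i)+\rho_i\big),\qquad|\rho_i|\leq2\bar v(Q_i)\leq2\delta(s_i).
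\end{equation}
If the chain is taut, a vertical leaf crossing $s_i$ separates the geodesics $(\xi_{i-1}',\xi_i)$ and $(\xi_i',\xi_{k+1})$. So these are the sides of $Q_i$. They pass near $p_{\xi_i}$ and $p_{\xi_i'}$ respectively. By (\ref{eq:box}), (\ref{eq:sub}) and (\ref{eq:dist}) we then also have
\begin{equation}\label{eq:rcrude}
|\rho_i|\leq C|s_i|_0 .
\end{equation}

\subsection*{Reduction to finite dimensions}

\begin{prop}\label{prop:key}
\begin{enumerate}
\item[(i)] If $v$ is not flat, then $\liminf\frac1n\log N(f_nv)\geq-\sigma$.
\item[(ii)] If $v$ is flat, there is $u\in H_J$ such that, for edges $s$,
\begin{equation}\label{eq:shadow}
|a(s)-u(s)|\leq x(s)^{1-o(1)}\quad\text{as }x(s)\to0.
\end{equation}
\item[(iii)] If $v$ is flat and $u$ satisfies (\ref{eq:shadow}), then at good times
\[
N(f_nv)\leq C\|u\|_n+\varepsilon_n,\qquad\|u\|_n\leq CN(f_nv)+\varepsilon_n .
\]
\end{enumerate}
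\end{prop}

\begin{proof}[Proof of (i)]
Choose a loop at every prong, $\Gamma$-equivariantly and measurably in $\omega$. For good $n$, pull back by $f_n$ the loops chosen at $T^n\omega$. Let $\gamma_\xi$ be the group element of the resulting loop at $\xi$. Let $r(\xi)$ be the sum of $a$ over its edges and of $\Psi$ over its interior junctions. The loop has boundedly many edges. They satisfy $|s|_n\leq C$, and so $\delta(s)\leq\varepsilon_n$ by Lemma \ref{lem:thin}.

Let $(\xi,\eta)$ be a junction and $d_n=d(p_{f_n\xi},p_{f_n\eta})$. Alternating translates of the loops at $\xi$ and $\eta$ form a periodic legal chain. Its period $\gamma=\gamma_\xi\gamma_\eta$ is nontrivial by (\ref{eq:nest}), and $l(f_n\gamma)\leq C+2d_n$. Since $|i(v,\gamma)|\leq N(f_nv)\,l(f_n\gamma)$, formulas (\ref{eq:period}) and (\ref{eq:chain}) give
\begin{equation}\label{eq:loop}
|r(\xi)+r(\eta)+2\Psi(\xi,\eta)|\leq C(1+d_n)N(f_nv)+\varepsilon_n .
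\end{equation}
For the three junctions formed from $\xi,\xi_-,\xi_+$, the distance $d_n$ is bounded at good times. Combining these three estimates with (\ref{eq:gauge}) gives, for every prong,
\begin{equation}\label{eq:r}
|r(\xi)|\leq CN(f_nv)+\varepsilon_n .
\end{equation}
Hence $|\Psi(\xi,\eta)|\leq C(1+d_n)N(f_nv)+\varepsilon_n$. It remains to show that $d_n\leq e^{\sigma n+o(n)}$ for a fixed junction at a vertex $P$.

The distance between the centres of two ideal triangles is at most $C+C\max m(Q)$, where $Q$ runs over boxes with corners among their vertices. This follows from (\ref{eq:box}) by changing one vertex at a time. So let $Q$ be a box whose corners are prongs at $P$. No leaf of $L_J^-$ separates two such prongs, so the interior of $Q$ misses $L_J^-$. For $\theta>\sigma$ we have $\supp E_\theta^-\subset L_J^-$, so $E_\theta^-$ vanishes on $Q$. Split $m$ by (\ref{eq:split}) at $T^n\omega$, with the sign $-$ and $t=\sigma$. At good times this gives
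\[
m(f_nQ)=(f_n^{-1}m)(Q)\leq(1+m(Q))e^{\sigma n+o(n)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (ii)]
Fix $j\in J$. In a triangle made of edges, the tallest side is a legal chain, and so is the path formed by the other two sides. Apply (\ref{eq:chain}) to both with the same extra prongs. As $v$ is flat, $a$ satisfies the triangle relation up to twice the sum of $\delta$ over the three sides.

We use the following facts from \cite[\S2]{G16}. The maximal singularity-free squares of $\operatorname{diag}(e^t,e^{-t})q_j$ define, for generic $t$, a triangulation by edges. As $t$ increases it changes by diagonal exchanges. Each edge is present at the time when its rectangle is a square. Starting from $t=0$, we get triangulations $\Delta_0,\Delta_1,\dots$, where $\Delta_k$ becomes $\Delta_{k+1}$ by one exchange at a time $t_k\to\infty$. Every sufficiently narrow edge occurs in one of them.

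Let $n=n(k)$ be the good time nearest to $t_k/\chi_j$. A singularity-free square at time $t_k$ is, in $q_j(T^n\omega)$, a rectangle with sides at most $e^{o(n)}$. So, with Lemma \ref{lem:thin}, the edges of $\Delta_k\cup\Delta_{k+1}$ satisfy
\[
|s|_n\leq e^{o(n)},\qquad x(s)=e^{-\chi_jn+o(n)},\qquad\delta(s)\leq e^{-\chi_jn+o(n)}.
\]
An exchange is determined by its two diagonals, and the number of saddle connections grows polynomially with their length \cite{M90}. So at most $e^{o(n)}$ indices $k$ have $n(k)=n$. Moreover
\[
\|u\|_n\leq e^{o(n)}\max_{s\in\Delta_k}|u(s)|\qquad(u\in H_j).
\]
This follows from Cramer's rule. In an integral basis chosen at $T^n\omega$, the functionals $u\mapsto u(s)$ have integer coefficients of size at most $e^{o(n)}$, and they span the dual space.

The triangle relations of $\Delta_k$ form one of finitely many linear systems. So there is $u^k\in H_j$ with $|u^k-a|\leq e^{-\chi_jn+o(n)}$ on $\Delta_k$. The difference $u^{k+1}-u^k$ satisfies the same bound on the common edges. By a triangle relation it does so on all of $\Delta_k$. Hence $\|u^{k+1}-u^k\|_n\leq e^{-\chi_jn+o(n)}$, and by (\ref{eq:osel})
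\[
\|u^{k+1}_\theta-u^k_\theta\|_0\leq e^{-(\chi_j+\theta)n+o(n)}.
\]
For $\theta>-\chi_j$ the sequence $u^k_\theta$ therefore converges to some $u_\theta$, and $\|u_\theta-u_\theta^k\|_0$ obeys the same bound. For $\theta=-\chi_j$, summing from the start gives $\|u^k_\theta\|_0\leq e^{o(n)}$. Put $u=\sum_{\theta>-\chi_j}u_\theta$. Then $\|u^k-u\|_n\leq e^{-\chi_jn+o(n)}$, which gives (\ref{eq:shadow}) for $s\in\Delta_k$.
\end{proof}

\begin{proof}[Proof of (iii)]
Fix $0<\epsilon<1$. For each edge $s$ of a taut chain, with error term $\rho$ in (\ref{eq:chain}), we have
\[
|a(s)+\rho-u(s)|\leq C_\epsilon\big(x(s)^{1-\epsilon}+x(s)\big).
\]
For small $x(s)$ this follows from (\ref{eq:shadow}) and Lemma \ref{lem:thin}. For the other edges $y(s)$ is bounded, so $|s|_0\leq C_\epsilon x(s)$, and we use (\ref{eq:acrude}) and (\ref{eq:rcrude}). For large good $n$,
\[
x(s)^{1-\epsilon}+x(s)\leq2e^{-(1-\epsilon)\tau_n}\big(1+e^{\tau_n}x(s)\big)\leq Ce^{-(1-\epsilon)\tau_n}|s|_n .
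\]
Thus $|a(s)+\rho|\leq(\|u\|_n+\varepsilon_n)|s|_n$, uniformly over all taut chains.

Let $1\ne\gamma\in\Gamma$. Fix a vertex $P$ and two prongs at it. Join $P$ to $\gamma^kP$ by a taut chain, possibly empty. Choose the extra prongs among the two fixed ones and their $\gamma^k$-translates. The chain crosses exactly the leaves separating $P$ from $\gamma^kP$, once each. So, as $k\to\infty$,
\[
\frac1k\sum_s|s|_n\longrightarrow\sum_{j\in J}i\big(f_n\gamma,\ \mu_j^-(T^n\omega)+\mu_j^+(T^n\omega)\big)\leq C\,l(f_n\gamma).
\]
Since $v$ is flat, (\ref{eq:period}) and (\ref{eq:chain}) give $|i(v,\gamma)|\leq C(\|u\|_n+\varepsilon_n)\,l(f_n\gamma)$. This is the first inequality.

For the second, choose measurably a triangulation of each $q_j$ by edges, and pull back those chosen at $T^n\omega$. Then $\|u\|_n\leq C\max|u(s)|$ over their edges. These edges have $|s|_n\leq C$, so $|u(s)-a(s)|\leq\varepsilon_n$. Let such an edge $s$ have ends $\xi,\xi'$, and let $\eta$ be a neighbour of $\xi'$. Follow $s$, then the loop at $\eta$, then $\gamma_\eta s$ backwards. This is another loop at $\xi$, of bounded size at time $n$, and its sum is $2a(s)+r(\eta)$. Using it in (\ref{eq:loop}) for the junction $(\xi,\xi_+)$ gives
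\[
|2a(s)+r(\eta)+r(\xi_+)|\leq CN(f_nv)+\varepsilon_n .
\]
Now apply (\ref{eq:r}).
\end{proof}

\begin{lem}\label{lem:model}
For each $u\in H_j$ there is a difference $v_u$ of two measured laminations with the following property. For any $J\ni j$, the signed current $v_u$ is flat, and $a(s)=u(s)$ on all sufficiently narrow edges. Here $u(s)=0$ over the other subsurfaces.
\end{lem}

\begin{proof}
Represent $u$ by a smooth closed anti-invariant form $\phi$ that vanishes near the singular points. By scaling we may assume that $\phi$ is small. Then $(dx,dy+\phi)$ defines a flat structure with the same singular points and the same vertical foliation. Let $\nu$ be its horizontal lamination. We compute $\Psi$ for $\nu$.

The two prongs of a junction form a geodesic in the new CAT(0) metric. So a nonsingular leaf $\ell$ of $\nu$ meets their union at most once. Hence $c_\ell(\xi)$ is the indicator that $\ell$ crosses the prong $\xi$, and $\nu$ is flat.

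Let $s$ be a narrow edge over $Y_j$, with ends $\xi,\xi'$. The top and bottom of its rectangle lie where $\phi=0$. So the leaves of $\nu$ meeting the rectangle cross it from one vertical side to the other, and their mass is $y(s)+u(s)$. On these leaves the integrand defining $\Psi(\xi,\xi')$ is $-1$. Any other leaf lies above or below them. It crosses at most one of the two prongs, and it separates $\xi$ from $\xi'$ exactly when it crosses one. So the integrand is $0$ there. Thus $a(s)=y(s)+u(s)$. Over the other subsurfaces $a=0$, since no leaf of $\nu$ separates two prongs of one lift. The same computation with $\phi=0$ applies to $\mu_j^+$. Take $v_u=\nu-\mu_j^+$.
\end{proof}

\subsection*{Conclusion of the proof}

\emph{Part (c).} Let $J$ contain all indices, and let $d_t=\#\{k:\theta_k>t\}$ for $t\geq0$. To $w\in E^+$ associate the function $u(s)=w(P,P')$, where $P,P'$ are the $L^+$-plaques at the endpoints of the saddle connection $s$. It satisfies the triangle relations, so $u\in H_J$. This map is equivariant. It is injective because any two vertices are joined by a taut chain. Comparing norms at good times shows that it preserves exponents. So $F_t^+$ has codimension at most $d_t$.

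Conversely, take a basis of the part of $H_J$ with exponents above $t$, each vector lying in one $H_j$. By Proposition \ref{prop:key}(iii), every nontrivial combination of the corresponding $v_u$ grows at a rate above $t$. So these $v_u$ span a complement of $F_t^+$ that lies in $V$. This proves (c). It also shows that the positive exponents of Section 2 are the positive $\theta_k$.

\emph{Existence of the limits.} Let $0=\kappa_0<\kappa_1<\dots<\kappa_p=\chi$ be $0$ and the distinct values of the $\chi_j$. Let $v\neq0$. By Section 2 we may assume that the upper growth rate of $N(f_nv)$ is at most $0$. Suppose that it is at most $-\kappa_{k-1}$. Apply Proposition \ref{prop:key} with $J=\{j:\chi_j\geq\kappa_k\}$, so that $\sigma=\kappa_{k-1}$ and $\kappa=\kappa_k$. There are three cases.
\begin{itemize}
\item If $v$ is not flat, the limit exists and equals $-\kappa_{k-1}$.
\item If $v$ is flat and $u$ has exponent above $-\kappa_k$, the limit exists and equals this exponent.
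\item Otherwise the upper growth rate is at most $-\kappa_k$, and we continue.
\end{itemize}
If we reach $-\kappa_p=-\chi$, the limit is $-\chi$ by (\ref{eq:step}). So $\theta(v)$ always exists, and it is either $0$ or an exponent of some $H_j$.

\emph{The set of values.} The value $-\chi_j$ is taken at $\mu_j^-$. Any other exponent of $H_j$ is taken at some $v_u$, by Proposition \ref{prop:key}(iii) with $J=\{j\}$. It remains to see that $0$ is a value exactly when it is one of the $\theta_k$. Let $J$ contain all indices.

Suppose that every vertex has three prongs. Then $Y_1=M$, $\dim H_1=6g-6$, and the $\theta_k$ are exactly the exponents of $H_1$. By (\ref{eq:gauge}) every $v$ is flat, so no other value occurs.

Suppose that some vertex has at least four prongs. Then (\ref{eq:dim}) is strict, so $0$ is one of the $\theta_k$. By (\ref{eq:four}), applied to four prongs at this vertex, $m$ is not flat. Subtract from $m$ a combination of the $v_u$ so as to land in $F_0^+$. The result is still not flat, so its exponent is $0$ by Proposition \ref{prop:key}(i). This proves (a) and (b), and finishes the proof of Theorem \ref{thm:main}.

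\subsection*{Additional arguments for Theorem \ref{thm:fine}}

We first show that $\chi_j$ is a simple exponent of $H_j$. Consider the symplectic complement of $\langle dx,dy\rangle$ in $H^1(\hat Y_j)^-$. Forni \cite[\S2]{F02} proved that on this space the logarithmic derivative of the Hodge norm along the Teichm\"uller flow is bounded in absolute value by a continuous function of the surface that is everywhere less than $1$. The flow line of $q_j$ stays in a fixed compact set during the intervals $[\tau_n,\tau_n+1]$ with $n$ good. These intervals have bounded overlap, once $\#\{k\in\mathbb Z:|\tau_k|\leq1\}$ is included among the constants bounded on $\Omega_0$. So their union has positive lower density, and the exponents on the complement are less than $\chi_j$.

Thus exactly $r$ indices, say $j\leq r$, have $\chi_j=\theta_1$. Since $r\leq2g-2<3g-3$, the number $t=\theta_{r+1}$ is nonnegative. The functionals $i(\cdot,\mu_j^-)$, $j\leq r$, vanish on $F_t^+$, because $\|f_nv\|\,l(f_n\mu_j^-)\to0$ there. They are dual to the $\mu_j^+$, and $F_t^+$ has codimension $r$. Hence for every current $\alpha$,
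\[
v=\alpha-\sum_{j\leq r}i(\alpha,\mu_j^-)\,\mu_j^+\in F_t^+,\qquad\|v\|\leq C\,l(\alpha).
\]
The estimate now follows from $|i(f_nv,\beta)|\leq C\|f_nv\|\,l(\beta)$ and the uniform growth bound on $F_t^+$.

By Theorem \ref{thm:main}(b) there is a signed current $\alpha-\alpha'$ with exponent $t$. The main terms for $\alpha$ and $\alpha'$ coincide, so the estimate cannot hold for both with a smaller exponent. This proves Theorem \ref{thm:fine}.

\subsection*{An example with $6g-6$ distinct exponents}

By \cite{St17} there are pants decompositions $\{a_k\}$ and $\{b_k\}$ of $M$ whose intersection matrix $G$ is invertible. Take the constant cocycle given by the product of Dehn twists $f=\prod T_{a_k}^{d_k}\prod T_{b_k}^{-1}$, and put $D=\operatorname{diag}(d_k)$. As in Penner's construction \cite{P88}, smoothing the weighted curves gives measured laminations $\nu(z)$, $z\in\mathbb R_+^{6g-6}$, with
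\[
f\nu(z)=\nu(Sz),\qquad S=\begin{pmatrix}I&DG\\0&I\end{pmatrix}\begin{pmatrix}I&0\\G^{T}&I\end{pmatrix}.
\]
Since $G$ is invertible, $z$ is a linear function of the intersection numbers of $\nu(z)$ with the $a_k$ and $b_k$. The eigenvalues of $S$ are the $\Lambda$ for which $\Lambda+\Lambda^{-1}-2$ is an eigenvalue of $DGG^T$. They are positive and distinct when $d_1\gg d_2\gg\dots\gg d_{3g-3}>0$.

Each eigenvalue $\Lambda>1$ gives a nonzero bounded functional on the span of the $\nu(z)$ that is multiplied by $\Lambda$ under $f$. It vanishes on the intersection of this span with $F_0^+$. So $\Lambda$ is an eigenvalue of $f$ on the finite-dimensional space $\B/F_0^+$. There are therefore $3g-3$ distinct positive exponents, and by symmetry all $\theta_k$ are distinct.

\end{document}
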